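\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=16pt

\title[Cartan geometries and locally symmetric varieties]{Holomorphic Cartan geometries and locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a projective manifold with a torsion--free holomorphic
Cartan geometry, of any type, has a finite \'etale covering which is
a flag bundle over an abelian scheme over a locally Hermitian symmetric
variety. Torsion is allowed if the group of the model is reductive.
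\\

\noindent
\textsc{R\'esum\'e.} Toute vari\'et\'e projective lisse munie d'une
g\'eom\'etrie de Cartan holomorphe sans torsion, de type quelconque, est,
\`a rev\^etement \'etale fini pr\`es, un fibr\'e en vari\'et\'es de
drapeaux sur un sch\'ema ab\'elien dont la base est hermitienne localement
sym\'etrique. La torsion est permise si le groupe du mod\`ele est r\'eductif.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed complex subgroup $H$ of a complex Lie group $G$. Write
$\mathfrak h\subset\mathfrak g$ for their Lie algebras and
$\mathfrak r$ for the solvable radical of $\mathfrak g$.

A \textit{holomorphic Cartan geometry} of type $G/H$ on a connected
complex manifold $M$ consists of a holomorphic principal $H$--bundle
$E_H\longrightarrow M$ and a holomorphic $\mathfrak g$--valued 1--form
$\omega$ on $E_H$ such that
\begin{itemize}
\item $\omega$ identifies every tangent space of $E_H$ with $\mathfrak g$,
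\item $\omega$ is equivariant for the adjoint action of $H$, and
\item $\omega$ restricts to the Maurer--Cartan form on the fibers.
\end{itemize}
Its \textit{curvature} is $d\omega+\frac12[\omega,\omega]$. The geometry
is \textit{flat} if the curvature vanishes, and \textit{torsion--free}
if the curvature takes values in $\mathfrak h$. The vector bundle
associated to an $H$--module $W$ is denoted by $E_H(W)$. Thus
$TM=E_H(\mathfrak g/\mathfrak h)$, and $\omega$ induces a holomorphic
connection on $E_H(\mathfrak g)$.

A \textit{locally symmetric variety} will mean a compact quotient of a
bounded symmetric domain by a discrete group acting freely. Points are
allowed as locally symmetric varieties, as abelian varieties and as flag
varieties.

The basic problem is to decide which projective manifolds have a
holomorphic Cartan geometry. Biswas and McKay \cite{BM1} showed that
those with $c_1=0$ are covered by abelian varieties. In
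\cite[Theorem 2]{BM2} they showed that any projective manifold with a
holomorphic Cartan geometry is a holomorphic bundle of flag varieties
\begin{equation}\label{drop}
M\,\longrightarrow\, M'
\end{equation}
over a projective manifold without rational curves, and that the same
form $\omega$ defines a Cartan geometry on $M'$, of type $G/H'$ with
$H\subset H'$. Kobayashi and Ochiai \cite{KO} characterized the ball
quotients among canonically polarized manifolds by the existence of a
holomorphic normal projective connection. Jahnke and Radloff \cite{JR}
found projective structures on abelian schemes over Shimura curves.
Flat geometries are studied in \cite{BM3}. The closest earlier work is
that of McKay \cite{Mc}, where $G/H$ is a flag variety. He proved that
$M'$ is then locally symmetric if it is of general type, and that it is
finitely covered by an abelian scheme if $K_{M'}$ is semiample.

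Here we determine the base of the abelian scheme, and we allow arbitrary
models. Theorem \ref{main} says that \textit{$M'$ has a finite \'etale
covering by an abelian scheme over a locally symmetric variety} in each
of the following cases:
\begin{itemize}
\item $G/H$ is arbitrary, and the curvature takes values in
$\mathfrak h+\mathfrak r$;
\item $G$ is reductive, while $H$ and the curvature are arbitrary;
\item the geometry is arbitrary, and $M'$ is of general type or has
Kodaira dimension at most two.
\end{itemize}
The first case contains all torsion--free geometries, and the third
contains all threefolds. In all three, the universal cover of $M$ is the
product of a flag variety, a vector space and a bounded symmetric domain.

We use the abundance theorem \cite{OA}: a nef canonical bundle of a
complex projective manifold is semiample. This recent result serves only
to make $K_{M'}$ semiample. It is not needed if semiampleness is assumed,
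or if $\dim M'\leq 3$, where it is classical.

There are two main new ingredients. Proposition \ref{bog} extends
Bogomolov's theorem \cite{Bo}, that $\Omega^p$ contains no big line
bundle when $p$ is less than the dimension, to weighted sums of the
conormal determinants of several foliations. It is proved by applying the
mass transport principle (see \cite{BLPS}, and \cite{Co} for foliations)
to the Bergman kernels of the leaves. For leafwise positivity of normal
bundles in codimension one, obtained from harmonic measures, compare
\cite{DK, DDK}. Proposition \ref{unif} is a uniformization criterion in
terms of a holomorphic connection, which need not be flat. Its proof was
suggested by the Weyl structures of \cite{CS}, which are also used in
\cite{Mc}.

\section{Bergman kernels on the leaves of a foliation}

Let $B$ be a connected projective manifold with a K\"ahler form $\beta$.
The curvature of a Hermitian line bundle $L$ is written
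$\Theta(L)=-\ddb\log|s|^2$, where $s$ is a local holomorphic frame.

Let $D$ be a holomorphic vector bundle on $B$ with a smooth Hermitian
metric, and let
$$
a\,:\,D\,\longrightarrow\, TB
$$
be a homomorphism of generic rank $\ell\geq1$. Choose a nonempty affine
open subset $U\subset B$ on which the rank is $\ell$, and assume that
$\mathcal G=a(D)|_U$ is integrable. Give $\mathcal G$ the quotient metric
from $D$, and give $K_B$ a smooth metric. Then the determinant of the
conormal bundle of $\mathcal G$,
\begin{equation}\label{L}
L\,=\,K_B\otimes\det\mathcal G\, ,
\end{equation}
is a Hermitian line bundle on $U$.

\begin{lemma}\label{berg}
For every $\varepsilon>0$ there is a function
$u:U\longrightarrow[-\infty,\infty)$, bounded above and finite almost
everywhere, whose restriction to each plaque of $\mathcal G$ is either
identically $-\infty$, or is quasi--plurisubharmonic with
$$
\ddb u\,\geq\,\Theta(L)-\varepsilon\beta\, .
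$$
\end{lemma}

\begin{proof}
Let $U_0$ be the union of the leaves in $U$ with trivial holonomy. Its
complement meets each transversal in a countable union of proper local
analytic subsets. So $U_0$ is a Borel set of full measure.

Transverse coordinates $z$ give a section
$e=\partial_{z_1}\wedge\partial_{z_2}\wedge\cdots$ of $L^{-1}$ which is
parallel for the Bott connection. It extends as a parallel section along
every leaf in $U_0$ that meets the chart. Let $dv$ be the volume form of
the leaves for the metric of $\mathcal G$. By \eqref{L},
\begin{equation}\label{mu}
d\mu\,=\,|e|^2\,dv\,dz
\end{equation}
is the smooth volume form of $B$ given by the metric on $K_B$; here $dz$
is suitably normalized Lebesgue measure. In particular $\mu(U)<\infty$.

Embed $B$ in a projective space and put $A=\mathcal O_B(\ell+1)$, with
the Fubini--Study metric. For $m\geq0$ set
$$
\mathcal L_m\,=\,\det\mathcal G^*\otimes A\otimes L^{-m}
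\,=\,K_B\otimes A\otimes L^{-m-1}.
$$
For a leaf $\Sigma\subset U_0$, let $\mathcal H_m(\Sigma)$ be the Hilbert
space of holomorphic sections of $\mathcal L_m$ over $\Sigma$ that are
square integrable for $dv$. Let $k_m(x,y)$ be its reproducing kernel, and
put
\begin{equation}\label{kappa}
\kappa_m(y)\,=\,\sup_{\|F\|\leq1}|F(y)|^2
\,=\,\int_\Sigma|k_m(x,y)|^2\,dv(x)\, .
\end{equation}
We will show that $\kappa_m$ is bounded and almost everywhere positive.

\textit{Step 1: $\kappa_m$ is bounded on $U_0$.}
The transpose of $\Lambda^\ell a$ embeds $L^{-1}$ holomorphically and
isometrically in $K_B^{-1}\otimes\Lambda^\ell D^*$. So an element
$F\in\mathcal H_m(\Sigma)$ is an $\ell$--form on $\Sigma$ with values in
a fixed smooth Hermitian vector bundle on $B$, and $\|F\|$ is its $L^2$
norm as a form of top degree.

Near any point of $B$, trivialize that bundle, and choose vector fields
$\xi_1,\ldots,\xi_\ell$ among the images under $a$ of a local frame of
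$D$. Since $B$ is compact, it is enough to bound
$|F(\xi_1,\ldots,\xi_\ell)(x)|$ by a fixed multiple of $\|F\|$ for $x$
near the given point. We may assume that the $\xi_j(x)$ are independent.

For $t$ in a small fixed polydisc $\Delta$, let $\gamma_x(t)$ be the
image of $x$ under the time one flow of $\sum t_j\xi_j$. The map
$(x,t)\longmapsto(x,\gamma_x(t))$ is analytic near a compact polydisc.
Hence the number of connected components of its fibers there is bounded
by some $\nu$ \cite[Theorem 3.14]{BiM}. The set
$\Delta'=\gamma_x^{-1}(U)$ is the complement of a proper analytic subset
of $\Delta$, so it is connected. The map $\gamma_x$ is tangent to
$\mathcal G$ near $0$, hence on $\Delta'$. It therefore sends $\Delta'$
into $\Sigma$, and it is at most $\nu$ to one on the set where it is an
immersion. It follows that
$$
\int_{\Delta'}|\gamma_x^*F|^2\,\leq\,C\nu\|F\|^2 ,
$$
where $C$ depends only on the trivialization. So $\gamma_x^*F$ extends
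holomorphically to $\Delta$. The mean value inequality at $t=0$ gives the
required bound.

\textit{Step 2: $\kappa_0>0$ on $U_0$.}
Since $U$ is affine, $\Sigma$ has a complete K\"ahler metric. Given
$x\in\Sigma$, let $s_j$ be a basis of the linear forms vanishing at $x$,
and multiply the metric of $A$ by $(\sum|s_j|^2)^{-\ell}$. The new
curvature is at least the Fubini--Study form. The weight is bounded below
by a positive constant, is singular on $\Sigma$ only at $x$, and is not
integrable there. Cut off a local holomorphic $A$--valued $\ell$--form
that is nonzero at $x$, and correct it using the $L^2$ existence theorem
for $\overline\partial$ on manifolds admitting a complete K\"ahler metric
\cite[Th\'eor\`eme 5.1]{De}. The correction vanishes at $x$. We get an
element of $\mathcal H_0(\Sigma)$ that is nonzero at $x$.

\textit{Step 3: measurability.}
Let $\mathcal R$ be the set of pairs of points of $U_0$ lying on a common
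leaf. It is a countable union of sets of the form
\begin{equation}\label{chart}
\big\{\big((w,z),(w',h(z))\big)\big\}\,\cap\,(U_0\times U_0)\, ,
\end{equation}
where $h$ is a holonomy map between two foliation charts. On such a set,
use local frames of $\mathcal L_m$ and consider, for constants $c$ and
$c'$, the function
$$
(x,y)\,\longmapsto\,\sup_{\|F\|\leq1}|cF(x)+c'F(y)|^2 .
$$
This function is upper semicontinuous. Indeed, a compact domain in a leaf
without holonomy lifts injectively to all nearby leaves. By Montel's
theorem and Fatou's lemma, sections of norm at most one on these leaves
subconverge to a section of norm at most one on the limit leaf.
Polarization now shows that $k_m$ is Borel on $\mathcal R$.

\textit{Step 4: if $\kappa_m>0$ almost everywhere, so is
$\kappa_{m+1}$.}
For $(x,y)\in\mathcal R$ put $J(x,y)=|e(y)|^2/|e(x)|^2$, where $e$ is
parallel along the leaf. The measures $|e(y)|^2\,dv(x)\,dv(y)\,dz$ on the
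sets \eqref{chart} do not depend on the transverse coordinates, so they
patch to a measure on $\mathcal R$. Integrate $|k_m|^2$ against it in the
two possible orders. Writing $\Sigma_x$ for the leaf of $x$, we get from
\eqref{mu} and \eqref{kappa} that
$$
\int_{U_0}\int_{\Sigma_x}|k_m(y,x)|^2J(x,y)\,dv(y)\,d\mu(x)
\,=\,\int_{U_0}\kappa_m(y)\,d\mu(y)\, .
$$
The right side is finite by Step 1. So for almost every $x$ the
holomorphic section $y\longmapsto k_m(y,x)\otimes e(y)$ belongs to
$\mathcal H_{m+1}(\Sigma_x)$. It is nonzero at $x$ if $\kappa_m(x)>0$.
This proves Step 4.

Being a Bergman kernel, $\kappa_m$ satisfies
$$
\ddb\log\kappa_m\,\geq\,-\Theta(\mathcal L_m)
\,=\,(m+1)\Theta(L)-\Theta(K_B\otimes A)
$$
on every leaf where it is not identically zero. Take $m$ large, and put
$u=(m+1)^{-1}\log\kappa_m$ on $U_0$ and $u=-\infty$ elsewhere.
\end{proof}

\begin{proposition}\label{bog}
Let $\mathcal G_1,\ldots,\mathcal G_r$ be foliations obtained as above,
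with Hermitian line bundles $L_i$ as in \eqref{L}. Let $L'_i$ be line
bundles on $B$ with smooth metrics such that
$\Theta(L'_i)\leq\Theta(L_i)$ on $\mathcal G_i$. If
$\sum b_i\,c_1(L'_i)$ is big for some positive rational numbers $b_i$,
then $\bigcap_i\mathcal G_i=0$ at a general point of $B$.
\end{proposition}

For a regular foliation one can take $D=\mathcal G_i$ and $L'_i=L_i$.

\begin{proof}
Suppose that $\mathcal K=\bigcap_i\mathcal G_i$ has positive generic
rank. By Kodaira's lemma there are $\delta>0$, a Zariski open set $U$,
and a smooth function $\psi$ on $U$ tending to $-\infty$ along
$B\setminus U$, with
$$
\sum b_i\Theta(L'_i)+\ddb\psi\,\geq\,2\delta\beta\, .
$$
We can shrink $U$ at will, by adding to $\psi$ a small multiple of
$\log|s|^2$ for a section $s$ of a line bundle, and decreasing $\delta$.
So assume that the $\mathcal G_i$ are defined on $U$ and that
$\mathcal K$ is a subbundle of $TU$. Take the functions $u_i$ of Lemma
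\ref{berg}, with $\varepsilon\sum b_i\leq\delta$. Then
$u=\psi+\sum b_iu_i$ has a finite supremum $u_0$, and
$\ddb u\geq\delta\beta$ along $\mathcal K$.

The set $\{u>u_0-1\}$ is relatively compact in $U$. Each of its points
$x$ is therefore the center of a disc of uniform size tangent to
$\mathcal K$. By the mean value inequality, $u$ takes a value at least
$u(x)+c$ on this disc, where $c>0$ is independent of $x$. This is
impossible when $u(x)>u_0-c$.
\end{proof}

\section{Connections on a canonically polarized manifold}

Now assume that $K_B$ is ample and $\dim B>0$. By the theorem of Aubin
and Yau, $B$ has a K\"ahler--Einstein metric. So $\Omega_B$ is an
orthogonal sum of parallel stable subbundles, all of the same positive
slope with respect to $K_B$. We rescale slopes so that this slope is $1$.
The tensor bundles built from these subbundles are Hermitian--Einstein.
Hence their holomorphic sections are zero if the slope is negative, and
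parallel if the slope is zero.

For a vector bundle $E$ and $s\in\mathbb R$, let $E^s$ be the largest
term of the Harder--Narasimhan filtration whose successive quotients all
have slope at least $s$.

\begin{proposition}\label{unif}
Let $E$ be a holomorphic vector bundle on $B$ with a holomorphic
connection $\nabla$, and let
$$
\phi\,:\,\Omega_B\,\longrightarrow\,\End(E)
$$
be a holomorphic homomorphism. Suppose that over some nonempty open set,
in the analytic topology, $E$ has a holomorphic frame in which
$\nabla=d+\alpha$, the matrices $\phi(\zeta)$ are strictly upper
triangular, and
\begin{equation}\label{liou}
\tr(\phi(\zeta)\,\alpha)\,=\,\zeta
\end{equation}
for every 1--form $\zeta$. Then $B$ is a locally symmetric variety.
\end{proposition}

\begin{proof}
Tensor products of semistable sheaves are semistable. Comparing slopes,
we find for local sections $\zeta$ of $\Omega_B$ and $t$ of $TB$ that
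\begin{equation}\label{hn}
\phi(\zeta)E^s\subset E^{s+1}\qquad\text{and}\qquad
\nabla_tE^s\subset E^{s-1}.
\end{equation}
For the second inclusion, note that $\nabla$ induces an
$\mathcal O_B$--linear map $TB\otimes E^s\longrightarrow E/E^{s-1}$.
It follows that the endomorphisms $\nabla_t(\phi(\zeta))$ preserve the
filtration. We will repeatedly use the following consequence of
\eqref{hn}.
\begin{itemize}
\item[$(*)$] A product of endomorphisms preserving the filtration has
trace zero if one of the factors is a value of $\phi$.
\end{itemize}

Near a general point of the given open set, the Harder--Narasimhan flag
and the flag of the frame have constant relative position. An upper
triangular change of frame then makes each $E^s$ the span of some of the
frame vectors. Such a change preserves \eqref{liou}. Let $\eta$ be the
constant diagonal matrix whose entries $\eta_p$ are the corresponding
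slopes. Then
$$
\tr\big(\eta\,\nabla_t(\phi(\zeta))\big)
\,=\,\sum_{p,q}(\eta_p-\eta_q)\,\alpha(t)_{pq}\,\phi(\zeta)_{qp}\, .
$$
By \eqref{hn}, only the terms with $\eta_q=\eta_p+1$ can be nonzero,
here and in \eqref{liou}. Therefore
\begin{equation}\label{eta}
\tr\big(\eta\,\nabla_t(\phi(\zeta))\big)\,=\,-\zeta(t)\, .
\end{equation}

Fix a stable parallel summand $W$ of $\Omega_B$, with projection
$\pi:\Omega_B\longrightarrow W$. We will show that the curvature of $W$
is parallel. View $\phi\circ\pi$ as a vector field with values in
$\End(E)$. Its divergence with respect to a local holomorphic volume form
$\upsilon=e^g\,dx^1\wedge\cdots\wedge dx^n$ is
$$
Z\,=\,\sum_i\nabla_{\partial_i}\big(\phi(\pi\,dx^i)\big)+\phi(\pi\,dg)\, .
$$
This endomorphism depends on $\upsilon$ but not on the coordinates, and
it preserves the filtration. By $(*)$, the functions $\tr Z^m$ do not
depend on $\upsilon$. They are therefore defined on all of $B$, and are
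constant. By \eqref{eta},
$$
\tr(\eta Z)\,=\,-\operatorname{rank}W\,\neq\,0\, .
$$
So $Z$ has nonzero trace on some graded piece, and is not nilpotent.
Choose $m\geq1$ with $\tr Z^m\neq0$.

By $(*)$ again,
$$
\zeta\,\longmapsto\,\pi\big(\tr(\nabla(\phi(\zeta))\,Z^{m-1})\big)
$$
is $\mathcal O_B$--linear and independent of $\upsilon$. It is a global
endomorphism of $W$, with trace $\tr Z^m$. As $W$ is stable, it is
multiplication by a constant $c\neq0$. For local sections $\zeta$ of $W$
put
$$
\nabla^\upsilon_t\zeta\,=\,-c^{-1}\,
\pi\Big(\tr\big(\nabla_t(\phi(\zeta))\cdot\nabla(Z^{m-1})\big)\Big)\, .
$$
Differentiating the identity $\tr(\phi(\zeta)Z^{m-1})=0$ shows that
$\nabla^\upsilon$ satisfies the Leibniz rule. So it is a local
holomorphic connection on $W$. The second derivatives of $g$ enter
$\nabla Z$ only as coefficients of values of $\phi$, and by $(*)$ they
drop out of $\nabla^\upsilon$. In a local frame of $W$ we thus have
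$$
\nabla^\upsilon\,=\,d+\Gamma(x,dg)\, ,
$$
where $\Gamma$ is holomorphic in $x$ and is a polynomial of degree less
than $m$ in the covector $dg$.

A change of coordinates translates this covector. So if the largest
degree occurring in $\Gamma$ is $k\geq1$, the part of degree $k$ is a
nonzero global section of
$$
\operatorname{Sym}^k(TB)\otimes\Omega_B\otimes\End(W)\, .
$$
This bundle has slope $1-k$. Hence
$\Gamma=\Gamma_0(x)+\Gamma_1(dg)$, where $\Gamma_1$ is a parallel tensor.

Write the K\"ahler--Einstein volume form as
$e^{\rho}|dx^1\wedge\cdots\wedge dx^n|^2$. The form $\partial\rho$
transforms under changes of coordinates exactly as $dg$ does. Hence
$d+\Gamma_0+\Gamma_1(\partial\rho)$ is a global smooth connection on $W$,
compatible with the holomorphic structure. The $(1,1)$--part $R'$ of its
curvature is obtained by applying $\Gamma_1$ to the Ricci form, so it is
parallel. Let $R$ be the curvature of the Levi--Civita connection on $W$.
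Then $R-R'$ is $\overline\partial$--exact. Both $R$ and $R'$ are
$\overline\partial$--harmonic: $R'$ because it is parallel, and $R$ by the
Bianchi identity and the Hermitian--Einstein equation. So $R=R'$.

This holds for every $W$, so the curvature of $B$ is parallel. Since the
Ricci curvature is negative, the universal cover of $B$ is a bounded
symmetric domain.
\end{proof}

\section{Manifolds without rational curves}

We need one fact from \cite[Section 2]{BM1}. On a projective manifold
with $c_1=0$, let $Q$ be a quotient bundle of a bundle with a holomorphic
connection. If $c_1(Q)=0$, then $Q$ is numerically flat. Consequently its
rational Chern classes vanish, and a nonzero section of any exterior power
of $Q$ has no zeros \cite[Proposition 1.16 and Corollary 1.19]{DPS}.

For conclusions like the next one under other hypotheses, see
\cite{Ho, JR, Mc}.

\begin{lemma}\label{scheme}
Let $M$ be a connected projective manifold without rational curves.
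Suppose that $K_M$ is semiample and that $TM$ is a quotient of a bundle
with a holomorphic connection. Then $M$ has a finite \'etale covering by
an abelian scheme over a projective manifold $B$ with $K_B$ ample.
\end{lemma}

\begin{proof}
Let $f:M\longrightarrow Y$ be the Iitaka fibration and put
$g=\dim M-\dim Y$. Since $K_M$ is numerically trivial on the fibers, the
locus where they have dimension greater than $g$ is covered by rational
curves \cite[Theorem 2]{Ka}. So $f$ is equidimensional. If $g=0$ this
means that $K_M$ is ample, and we are done. Assume $g>0$. A general fiber
has trivial normal bundle and $c_1=0$. By the fact above it has $c_2=0$,
so by Yau's theorem it is an \'etale quotient of an abelian variety.

We first show that the fibers form a regular foliation. Let $Z$ be the
closure, in the Grassmann bundle of $g$--planes in $TM$, of the set of
tangent spaces to the general fibers. Take $(x,\Pi)\in Z$. Choose a smooth
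pointed curve $(C,o)\longrightarrow Z$ sending $o$ to $(x,\Pi)$ and whose
general point lies over a general fiber. After a finite base change, the
generic fiber of $M\times_YC$ has an \'etale covering by an abelian
variety $A$ over $\mathbb C(C)$, with origin above the given section. Let
$\overline A$ be the normalization in $A$ of the main component of
$M\times_YC$. After another base change, its fiber over $o$ is generically
reduced.

Let $N$ be the N\'eron model of $A$ \cite{BLR}. As $N$ is smooth and $M$
has no rational curves, $A\longrightarrow M$ extends to a morphism
$a:N\longrightarrow M$. The smooth locus of $\overline A\longrightarrow C$
maps to $N$ by the N\'eron property, and the fibers of $\overline A$ are
finite over $M$. So some component of $N_o$ is generically finite over
its image in $M$. The orbits of a connected linear subgroup of $N_o$ are
rational varieties, and hence are contracted by $a$. So any such subgroup
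is trivial, and $N$ is an abelian scheme near $o$. On $N_o$ the bundle
$a^*TM$ is numerically flat. The nonzero section $\Lambda^g\,da$ of
$\Lambda^ga^*TM$ therefore has no zeros. Thus $a|_{N_o}$ is an immersion
onto a component of a fiber of $f$. By continuity its tangent planes lie
in $Z$, and $\Pi$ is one of them.

A fiber of $f$ has finitely many local branches at $x$, so there are
finitely many possibilities for $\Pi$. The birational morphism
$Z\longrightarrow M$ is thus finite, and hence an isomorphism. This gives
a regular foliation of $M$ whose leaves are compact \'etale quotients of
abelian varieties. The holonomy groups are finite, because they preserve
the restriction of $f$ to a transversal, which is a finite map germ.

Let $A_x$ be the covering of the holonomy cover of the leaf through $x$
that corresponds to the translation lattice, with origin over $x$. It is
an abelian variety. By Bieberbach's theorem this lattice is the unique
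maximal normal abelian subgroup of the fundamental group. Reeb stability
therefore shows that the $A_x$ form a holomorphic family
$\mathcal A\longrightarrow M$, and that the covering maps
$a_x:A_x\longrightarrow M$ depend holomorphically on $x$.

Fix an ample line bundle $\mathcal L$ on $M$, and consider the section
$$
\sigma(x)\,=\,a_x^*\mathcal L\otimes(-1)^*a_x^*\mathcal L^{-1}
\,\in\,\operatorname{Pic}^0(A_x)
$$
of the dual family. Moving $x$ along its leaf to $a_x(p)$ replaces $a_x$
by its translate by $p$. This adds $2\varphi(p)$ to $\sigma$, where
$\varphi:A_x\longrightarrow\operatorname{Pic}^0(A_x)$ is the isogeny
defined by $a_x^*\mathcal L$. So the zero set of $\sigma$ is a nonempty
submanifold of codimension $g$, transverse to the leaves. Let $B$ be a
component of it. The Jacobian of $\mathcal A|_B\longrightarrow M$ is
nonzero along the zero section. On each fiber it is a section of a
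numerically trivial line bundle, so it vanishes nowhere. Hence
$\mathcal A|_B$ is a finite \'etale covering of $M$.

This covering has Kodaira dimension $\dim B$, and it is smooth over $B$
with fibers of Kodaira dimension zero. By \cite[Theorem A]{PS}, these
properties imply that $B$ is of general type. As $B\subset M$ has no
rational curves, $K_B$ is nef, hence semiample by the base point free
theorem. It is then ample by the case $g=0$.
\end{proof}

\section{Cartan geometries and locally symmetric varieties}

Let $(E_H,\omega)$ be a holomorphic Cartan geometry of type $G/H$ on a
projective manifold $M$. Replacing $H$ by a subgroup of finite index, and
$M$ by a finite \'etale covering, we assume that the Zariski closure of
$\Ad(H)$ in $\operatorname{Aut}(\mathfrak g)$ is connected.

Let $\mathbf G\subset\operatorname{Aut}(\mathfrak g)$ be the smallest
algebraic subgroup containing $\Ad(H)$ and $\exp(\ad\mathfrak g)$. It is
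connected. For any $\mathbf G$--module $W$, the form $\omega$ induces a
holomorphic connection on $E_H(W)$. Let $S$ be the quotient of
$\mathbf G$ by its radical, and let $\mathfrak s$ be the Lie algebra of
$S$. We have compatible homomorphisms $H\longrightarrow S$ and
$\mathfrak g\longrightarrow\mathfrak s$. The image of $\mathfrak g$ is an
ideal of $\mathfrak s$. So it is semisimple, $\mathfrak r$ maps to zero,
and the image is the Lie algebra of a normal algebraic subgroup $S_1$.

If a parabolic subgroup $P\subset S$ contains the image of $H$, then
$S=S_1P$. We thus get an exact sequence of vector bundles
$$
0\,\longrightarrow\,D_P\,\longrightarrow\,TM\,\longrightarrow\,
N_P:=E_H(\mathfrak s/\mathfrak p)\,\longrightarrow\,0\, .
$$
The Killing form identifies $N_P^*$ with $E_H(\mathfrak n)$, where
$\mathfrak n$ is the nilradical of $\mathfrak p$. The preimage of
$\mathfrak p$ in $\mathfrak g$ is a subalgebra containing
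$\mathfrak h+\mathfrak r$. Therefore $D_P$ is integrable if the curvature
takes values in $\mathfrak h+\mathfrak r$.

The next lemma uses instability theory in the way it is used for
observable subgroups in \cite{Su}.

\begin{lemma}\label{kempf}
If $c_1(K_M)\neq0$ in rational cohomology, then the image of $H$ lies in
a proper parabolic subgroup $P\subset S$ such that
\begin{equation}\label{K}
c_1(K_M)\,=\,\sum_{i=1}^r b_i\,c_1(N_{P_i}^*)
\end{equation}
with positive rational numbers $b_i$. Here $P_1,\ldots,P_r$ are the
maximal parabolic subgroups containing $P$.
\end{lemma}

\begin{proof}
The bundle $K_M$ is associated to the $H$--stable line
$\det(\mathfrak g/\mathfrak h)^*\subset\Lambda^{\dim M}\mathfrak g^*$.
This line injects into some irreducible $\mathbf G$--subquotient $W$, of
dimension $k$ say. The radical of $\mathbf G$ acts on $W$ by scalars, so
$W'=W^{\otimes k}\otimes(\det W)^{-1}$ is an $S$--module. It contains an
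$H$--stable line $\mathbb Cw$ whose associated line bundle has class
$k\,c_1(K_M)$, because $E_H(\det W)$ has a holomorphic connection.

If some homogeneous $S$--invariant polynomial of positive degree were
nonzero at $w$, this line bundle would be torsion. So $w$ is unstable.
Let $\lambda$ be an optimal destabilizing one--parameter subgroup for the
Killing norm, and let $P$ be its parabolic subgroup. Then $P$ contains the
stabilizer of $\mathbb Cw$ \cite{Ke}. Let $j>0$ be the least
$\lambda$--weight occurring in $w$. By \cite[Proposition 1.12]{RR}, some
homogeneous $P$--semi-invariant polynomial on $W'_{\geq j}/W'_{>j}$ is
nonzero at $w$ and has as its character $\chi$ a positive multiple of the
Killing dual of $\lambda$. So $\chi$ restricts to a positive power of the
character of $H$ on $\mathbb Cw$. Now $\chi$ is a positive combination of
the fundamental weights of the $P_i$, and each of these is a positive
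multiple of the character of $\det(\mathfrak s/\mathfrak p_i)^*$. This
gives \eqref{K}.
\end{proof}

Next let $f:M\longrightarrow B$ be a projective abelian scheme over a
projective manifold. Identify $B$ with the zero section, so that
$TM|_B=TB\oplus V$, where $V$ is the bundle of Lie algebras of the fibers.
Give this sum an orthogonal metric that restricts to the Hodge metric on
$V$.

\begin{lemma}\label{hodge}
Let $D\subset TM$ be a subbundle of degree zero on the fibers of $f$, and
put $N=TM/D$. Let $\mathcal G$ be the image of
$a=df:D|_B\longrightarrow TB$, over an open set where $a$ has maximal
rank. Then
$$
\Theta(\det N^*|_B)\,\leq\,\Theta(K_B\otimes\det\mathcal G)
\quad\text{on }\mathcal G\, ,
$$
where $\mathcal G$ has the quotient metric from $D|_B$. If $D$ is
integrable, so is $\mathcal G$.
\end{lemma}

\begin{proof}
Fix $b\in B$ and put $\Lambda=H_1(M_b,\mathbb Z)$. Near $b$ we have the
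Hodge sequence
$$
0\,\longrightarrow\,\mathcal F\,\longrightarrow\,
\Lambda\otimes\mathcal O_B\,\longrightarrow\,V\,\longrightarrow\,0\, .
$$
Each $\lambda\in\Lambda_{\mathbb C}$ gives a local section of $V$, and so
a fiberwise translation $\tau_\lambda$. This is an action of
$\Lambda_{\mathbb C}/\Lambda$, which is a product of copies of
$\mathbb C^*$.

Put $k=\operatorname{rank}D$. The bundle $\bigwedge^kTM|_{M_b}$ has a
filtration, invariant under the $\tau_\lambda$, whose quotients are
trivial bundles with translation invariant sections. Its degree zero line
subbundle $\det D|_{M_b}$ is therefore trivial. Moreover
$\Lambda_{\mathbb C}/\Lambda$ acts unipotently on
$H^0(M_b,\bigwedge^kTM)$, and hence acts trivially. It follows that $D$ is
invariant under every $\tau_\lambda$. The generators of these translations
commute and span $\ker df$. So if $D$ is integrable, then
$D+\ker df=df^{-1}(\mathcal G)$ is integrable, and so is $\mathcal G$.

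For $\lambda\in\mathcal F_b$, the map $\tau_\lambda$ fixes the origin of
$M_b$, and its derivative there is
$$
(t,v)\,\longmapsto\,(t,v+\theta_t(\lambda))\, .
$$
Here $\theta_t:\mathcal F_b\longrightarrow V_b$ is the Kodaira--Spencer
map, up to sign. The invariance of $D$ gives
$\theta_t(\mathcal F_b)\subset D\cap V$ for $t\in\mathcal G_b$. By
Griffiths' formula \cite{Gr}, the curvature of $V^*$ in the direction $t$,
evaluated on $\xi\in V^*_b$, is $|\xi\circ\theta_t|^2$. This vanishes if
$t\in\mathcal G$ and $\xi$ lies in the subbundle $Q=(V/(D\cap V))^*$.
Curvature decreases in subbundles, so $\Theta(\det Q)\leq0$ on
$\mathcal G$. The inequality now follows from the isometry
$$
\det N^*|_B\,=\,K_B\otimes\det V^*\otimes\det D|_B
\,=\,(K_B\otimes\det\mathcal G)\otimes\det Q\, .\qedhere
$$
\end{proof}

\begin{theorem}\label{main}
Let $M$ be a connected complex projective manifold with a holomorphic
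Cartan geometry of type $G/H$, and let $M\longrightarrow M'$ be the flag
bundle \eqref{drop}. Assume one of the following:
\begin{enumerate}
\item the curvature takes values in $\mathfrak h+\mathfrak r$ (for
example, the geometry is torsion--free);
\item $G$ is a reductive linear algebraic group;
\item $M'$ is of general type or has Kodaira dimension at most two.
\end{enumerate}
Then $M'$ has a finite \'etale covering by an abelian scheme over a
locally symmetric variety.
\end{theorem}

\begin{proof}
The hypotheses pass to the geometry on $M'$ and to finite \'etale
coverings. So assume that $M=M'$, and that the Zariski closure of $\Ad(H)$
is connected. As $M$ has no rational curves, $K_M$ is nef by the cone
theorem, and hence semiample by abundance. By Lemma \ref{scheme} we may
assume that $M$ is an abelian scheme $f:M\longrightarrow B$ with $K_B$
ample. We may also assume that $\dim B>0$. Then
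$K_M=f^*(K_B\otimes\det V^*)$, and $K_B\otimes\det V^*$ is ample because
$V^*$ is nef. We will verify the hypothesis of Proposition \ref{unif}.

\textit{Cases (1) and (3).} Take $P$ as in Lemma \ref{kempf}. We claim
that
\begin{equation}\label{vert}
D_P|_B\,\subset\,V\, .
\end{equation}
On a fiber of $f$, the bundle $\Omega_M$ is an extension of trivial
bundles, so each $N_{P_i}^*$ has nonpositive degree there. By \eqref{K}
all these degrees are zero. Hence Lemma \ref{hodge} applies to each
$D_{P_i}$, and gives a distribution $\mathcal G_i$ on a Zariski open
subset of $B$. In case (1) the $\mathcal G_i$ are integrable by that
lemma. If the Kodaira dimension is at most two, they are integrable
because $\dim B\leq2$. Restricting \eqref{K} to $B$ shows that
$\sum b_i\,c_1(N_{P_i}^*|_B)$ is ample. So $\bigcap_i\mathcal G_i=0$ at a
general point. This is obvious if some $\mathcal G_i$ is zero, and
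otherwise follows from Proposition \ref{bog} with
$L'_i=\det N_{P_i}^*|_B$. Since $df(D_P)\subset\bigcap_i\mathcal G_i$, we
get \eqref{vert}.

If $M$ is of general type, then $M=B$. The principal $S$--bundle
associated to $E_H$ has a holomorphic connection, so its rational
characteristic classes vanish \cite{At}. By Borel's presentation of
$H^*(S/P,\mathbb Q)$, every polynomial of degree greater than $\dim S/P$
in the classes $c_1(N_{P_i})$ vanishes, provided it is homogeneous. As
$c_1(K_M)^{\dim M}\neq0$, we get $\dim S/P\geq\dim M$ from \eqref{K}. So
$D_P=0$, and \eqref{vert} holds here too.

Put $E=E_H(\mathfrak s)|_B$. By \eqref{vert} we have a homomorphism
$$
\phi\,:\,\Omega_B\,\stackrel{f^*}{\longrightarrow}\,N_P^*|_B
\,=\,E_H(\mathfrak n)|_B\,\stackrel{\ad}{\longrightarrow}\,\End(E)\, .
$$
A local section of $E_H|_B$, together with a basis of $\mathfrak s$ in
which $\ad\mathfrak n$ is strictly upper triangular, gives a frame of $E$.
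The connection matrix $\alpha$ in this frame is $\ad$ of the image of
$\omega$ in $\mathfrak s$. Since $N_P^*$ is identified with
$E_H(\mathfrak n)$ by the Killing form,
$$
\tr(\phi(\zeta)\,\alpha(t))\,=\,(f^*\zeta)(t)\,=\,\zeta(t)
$$
for $t\in TB$. So Proposition \ref{unif} applies.

\textit{Case (2).} Here $\mathfrak g=\mathfrak z\oplus\mathfrak s$, where
$\mathfrak z$ is the center. The group $H$ acts on $\mathfrak z$ through a
finite group, hence trivially by our connectedness assumption. Put
$E=E_H(\mathfrak s)|_B$, and identify $E$ with $E^*$ by the Killing form.
Since $H^0(B,TB)=0$, the inclusion
$$
\Omega_B\,\subset\,\Omega_M|_B\,\subset\,E_H(\mathfrak g^*)|_B
$$
takes values in $E$, and hence in $E^1$. Let $\phi$ be its composite with
$\ad$. As above, \eqref{liou} holds in the frame given by any local
section of $E_H|_B$. It remains to choose the section so that $\phi$ is
strictly upper triangular.

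The bracket respects the Harder--Narasimhan filtration of $E$. At a
general point, $E^0$ is a parabolic subalgebra whose nilradical is the
part $E^{>0}$ of positive slope \cite[Section 10]{AB}. The bundle
$TM|_B=TB\oplus V$ has no subsheaf of positive slope. So $E^{>0}$ maps to
zero in it, that is, $E^{>0}\subset E_H(\mathfrak h)$.

The parabolic subalgebras $\mathfrak q\subset\mathfrak s$ with nilradical
in $\mathfrak h$ form finitely many orbits of the identity component
$H^0$, and these orbits are compact. To see this, fix a maximal solvable
subalgebra $\mathfrak b_0\subset\mathfrak h$ and a Borel subalgebra
$\mathfrak b\subset\mathfrak s$ with
$\mathfrak b_0\subset\mathfrak z\oplus\mathfrak b$. After conjugation by
$H^0$, the nilradical of $\mathfrak q$ lies in $\mathfrak b_0$. It
consists of nilpotent elements of $\mathfrak s$, so it lies in
$[\mathfrak b,\mathfrak b]$. Taking orthogonal complements gives
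$\mathfrak b\subset\mathfrak q$. There are finitely many such
$\mathfrak q$, and each has a compact orbit because $\mathfrak b_0$
normalizes it.

Near a general point of $B$, we can therefore choose a holomorphic section
of $E_H|_B$ in which $E^0$ is a constant subalgebra $\mathfrak q$. The
bundle $\Omega_B\subset E^1$ lies in its nilradical. So $\phi$ is strictly
upper triangular in a suitable basis of $\mathfrak s$, and Proposition
\ref{unif} applies.
\end{proof}

\begin{corollary}
Under any of the hypotheses of Theorem \ref{main}, the universal cover of
$M$ is biholomorphic to $X\times\mathbb C^g\times\mathcal D$, where $X$ is
a flag variety and $\mathcal D$ is a bounded symmetric domain. Every such
product covers a projective manifold with a flat holomorphic Cartan
geometry.
\end{corollary}

\begin{proof}
The universal cover of $M'$ is the total space of the pullback of $V$ to
the universal cover $\mathcal D$ of $B$. By the Oka--Grauert principle this
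vector bundle is trivial, and so is the pullback of the flag bundle to
$\mathbb C^g\times\mathcal D$. For the converse, take the product of $X$,
an abelian variety and a smooth compact quotient of $\mathcal D$.
\end{proof}

Two questions are not settled here. We do not know whether Theorem
\ref{main} holds when all three hypotheses fail. The only missing step is
the integrability of the $\mathcal G_i$. Also, we do not determine which
abelian schemes over a given locally symmetric variety have a Cartan
geometry.

\end{document}
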